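\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[citecolor=blue,colorlinks]{hyperref}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\Dir}{\mathcal{D}}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ch}{ch}

\title{Positive Scalar Curvature Meets Classifying Spaces}
\author{Claude}
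\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that if a closed manifold of dimension $n\ge5$ has positive scalar curvature, then every map from it to the classifying space of a torsion-free group can be deformed into the $(n-2)$-skeleton. This is the strong form of Gromov's macroscopic dimension conjecture. In dimension four it holds after adding copies of $\mathbb S^2\times\mathbb S^2$. The proof uses the recent spectral width theorem of OpenAI. Independently of that theorem, we show that the fundamental class of a closed spin manifold of positive scalar curvature vanishes in $KO_n(B\Gamma)$ for every torsion-free group $\Gamma$, and that its higher $\widehat A$-genera vanish for every group. No form of the Novikov conjecture is assumed.
\end{abstract}

\maketitle

\section{Introduction}

This article is about the topological content of Gromov's macroscopic dimension conjecture \cite{Gro96}, according to which a bound $\Sc\ge1$ on an $n$-manifold leaves at most $n-2$ large directions. Wang, Xie, Zhu and Zhu \cite{WXZZ} made this precise for non-collapsed limits of manifolds with non-negative Ricci curvature: such a limit splits off at most $n-2$ lines, and its first Betti number is at most $n-2$. Two metric forms of the conjecture have since been obtained, the volume growth bound under non-negative Ricci curvature \cite{Ant26,Ge26,KZ26} and the Urysohn width bound \cite{OAIwidth,OAIspec}.

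For a closed manifold $M$ with torsion-free fundamental group the conjecture has a stronger, purely topological form: the classifying map should deform into the $(n-2)$-skeleton (see \cite{Gro96,BD10}). The width bound does not give this directly. On $M$ itself, a fiber of bounded diameter may carry the whole fundamental group. On the universal cover, the map to an $(n-2)$-complex is not equivariant. Our first theorem closes this gap.

\begin{theorem}\label{thm:skeleton}
Let $M$ be a closed connected $n$-manifold that admits a metric of positive scalar curvature. Let $\Gamma$ be a torsion-free group and $f:M\to B\Gamma$ a continuous map.
\begin{enumerate}
\item If $n\ge5$, then $f$ is homotopic to a map into the $(n-2)$-skeleton of $B\Gamma$.
\item If $n=4$, then $f$ is homotopic to a map into the $3$-skeleton. Moreover, for some $l\ge0$ the composition
\[
M\,\#\,l(\mathbb S^2\times\mathbb S^2)\longrightarrow M\longrightarrow B\Gamma
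\]
of $f$ with the collapse map is homotopic to a map into the $2$-skeleton.
\end{enumerate}
\end{theorem}

\begin{remark}
The manifold need not be spin or orientable, and $B\Gamma$ need not be finite-dimensional. The example $\mathbb S^2\times\mathbb T^{n-2}$ shows that $n-2$ is optimal, and $\R P^n$ shows that torsion must be excluded. For $n\le3$, the conclusion of (1) follows from the known classification of manifolds of positive scalar curvature. Our proof uses one result from a recent preprint, the width theorem of \cite{OAIspec}, which is stated as Theorem \ref{thm:width} below.
\end{remark}

We do not know how to remove the summands $\mathbb S^2\times\mathbb S^2$ in dimension four, and Theorem \ref{thm:skeleton} says nothing about classifying spaces of groups with torsion. Both points are covered by the following expected statement, which we do not prove.

\begin{conjecture}
If $M^n$ is closed and has positive scalar curvature, then its universal cover maps equivariantly to an $(n-2)$-dimensional $\pi_1(M)$-complex with finite stabilizers.
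\end{conjecture}

The homological consequences of Theorem \ref{thm:skeleton} need no stabilization.

\begin{corollary}\label{cor:inessential}
In the setting of Theorem \ref{thm:skeleton}, with $n\ge4$, the map $f^*:H^j(B\Gamma;A)\to H^j(M;A)$ is zero for every $\Gamma$-module $A$ and every $j\ge n-1$. Furthermore $f_*[M]=0$ in $H_n(B\Gamma;\Z/2)$, and also in $H_n(B\Gamma;\Z)$ if $M$ is oriented. In particular, an essential closed manifold with torsion-free fundamental group has no metric of positive scalar curvature.
\end{corollary}

Let us compare these statements with earlier work. Bolotov and Dranishnikov \cite{BD10} obtained the deformation into the $(n-2)$-skeleton for spin manifolds whose group satisfies the strong Novikov conjecture and has $ko_n(B\Gamma)\to KO_n(B\Gamma)$ injective. Aspherical manifolds of dimensions four and five were treated by Chodosh--Li \cite{CL24} and Gromov \cite{Gro20}. Recently OpenAI \cite{OAIrat} proved that $f_*[M]=0$ in $H_n(B\Gamma;\Q)$ for all groups, and in \cite{OAIwidth} the macroscopic dimension bound for universal covers. The rational statement does not see torsion classes, nor the further obstruction to passing from the $(n-1)$-skeleton to the $(n-2)$-skeleton. It is also known that a drop of macroscopic dimension does not by itself imply inessentiality \cite{Dra11}.

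\bigskip
Next we consider spin manifolds. Gromov and Lawson \cite{GL83} conjectured that positive scalar curvature is governed by the image in $KO_n(B\Gamma)$ of the $KO$-fundamental class $[M]_{KO}$. We prove the obstruction half of their conjecture for all torsion-free groups, and its rational version for all groups. This part of the article does not use Theorem \ref{thm:width}.

\begin{theorem}\label{thm:spin}
Let $M$ be a closed connected spin $n$-manifold that admits a metric of positive scalar curvature. Let $\Gamma$ be a discrete group and $f:M\to B\Gamma$ a continuous map.
\begin{enumerate}
\item If $\Gamma$ is torsion-free, then $f_*[M]_{KO}=0$ in $KO_n(B\Gamma)$.
\item For arbitrary $\Gamma$ and every $x\in H^*(B\Gamma;\Q)$,
\[
\big\langle\widehat A(M)\cup f^*x,\,[M]\big\rangle=0 .
\]
\end{enumerate}
\end{theorem}

Together with the existence theorem of Rosenberg and Stolz \cite{RS95}, this settles the stable existence problem for torsion-free groups. Let $J$ be a Bott manifold, that is, a closed simply connected spin $8$-manifold with $\widehat A(J)=1$.

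\begin{corollary}\label{cor:stable}
Let $M^n$ be a closed connected spin manifold with torsion-free fundamental group $\Gamma$ and classifying map $f$. Then $M\times J^l$ admits positive scalar curvature for some $l\ge0$ if and only if $f_*[M]_{KO}=0$ in $KO_n(B\Gamma)$.
\end{corollary}

\begin{remark}
Rosenberg \cite{Ros83,Ros86} derived the two conclusions of Theorem \ref{thm:spin} from the injectivity, respectively the rational injectivity, of the assembly map. This has been verified for large classes of groups, see for example \cite{Yu00}. To our knowledge neither conclusion was known without a hypothesis of this kind; for the related vanishing of simplicial volume see \cite{MWXYZ,OAIrat}. We make no claim about the assembly map itself. The factor $J^l$ in Corollary \ref{cor:stable} cannot be dropped \cite{DSS03}.
\end{remark}

\bigskip
We now explain the main idea. Obstructions to positive scalar curvature become effective once there is a map with small Lipschitz constant to a fixed model space. In \cite{WXZZ} such maps come from the splitting of a Ricci limit. Here we produce them by enlarging the metric. Proposition \ref{prop:stretch} shows that $m$ given $1$-Lipschitz functions can be made to have arbitrarily small gradients, after moving each by at most $\eta$, at a cost of
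\[
O\big(n\,\eta^{-2}\log m\big)
\]
in weighted scalar curvature. The deformation is a variant of the weighted graph deformation with tangent barriers in \cite{OAIrat} and \cite[Section 3]{OAIint}, whose curvature identity goes back to Schoen and Yau \cite{SY81}. Our variant is designed to give the first power of $\log m$. A covering space of $M$ is described at scale $\rho$ by $e^{O(\rho)}$ functions, so for $\eta$ comparable to $\rho$ the cost is $O(1/\rho)$, whatever the group is.

The functions are treated one at a time, and the choice of an order destroys the symmetry under $\Gamma$. In \cite{OAIint} symmetry is restored by averaging over a probability space, and we do the same for Theorem \ref{thm:spin}(2). For the integral statements we instead let the choices vary continuously over a Rips complex of $\Gamma$. Its dimension is again $e^{O(\rho)}$, so one complex can serve both as the target and as the parameter space. The manifold $M$ is then recovered as the preimage of the diagonal, as in the descent principle for the Novikov conjecture \cite{Roe96}.

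\bigskip
Section \ref{sec:prelim} states the results that we quote and constructs the stretched metrics and their families. The statements of this introduction are proved in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Weighted scalar curvature, width and index}

For a metric $h$ and a function $\phi$, write
\[
\Sc(h,\phi)=\Sc_h-2\Delta_h\phi-|d\phi|_h^2,\qquad \dv_\phi U=e^{-\phi}\dv_h(e^\phi U).
\]
The first quantity is Perelman's scalar curvature for the measure $e^\phi dV_h$. The operator $\dv_\phi$ depends only on that measure. Expanding $\int|2d\xi-\xi\,d\phi|^2\ge0$ gives
\begin{equation}\label{eq:form}
\int\big(4|d\xi|^2+\Sc_h\,\xi^2\big)\,dV_h\ \ge\ \int\Sc(h,\phi)\,\xi^2\,dV_h
\end{equation}
for compactly supported Lipschitz functions $\xi$.

\begin{theorem}[\cite{OAIspec}]\label{thm:width}
For every $d\ge4$ there is a constant $w_d$ with the following property. Suppose that a complete connected Riemannian $d$-manifold without boundary satisfies $-4\Delta+\Sc\ge1$ as quadratic forms. Then it has a continuous map to a simplicial complex of dimension at most $d-2$, all of whose fibers have diameter at most $w_d$.
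\end{theorem}

Suppose now that the manifold is spin and that $\Sc(h,\phi)\ge\frac14$. Let $\Dir_E$ be the Dirac operator twisted by a bundle $E$ with curvature $R^E$. The Lichnerowicz formula, Kato's inequality and \eqref{eq:form} give
\begin{equation}\label{eq:gap}
\|\Dir_Es\|^2\ge\Big(\frac1{16}-C_n\sup|R^E|\Big)\|s\|^2
\end{equation}
for compactly supported sections $s$. We combine this with two standard index theorems.

\begin{theorem}[Index theorem for families, \cite{AS71,CS84,Kuc97}]\label{thm:family}
Let $p:W\to N$ be a smooth fiber bundle over a closed manifold. Suppose that its vertical tangent bundle has rank $n$, a spin structure, and a metric that is complete on each fiber. Let $E$ be a $\Z/2$-graded Euclidean bundle with connection on $W$. Let $\Phi$ be an odd symmetric endomorphism of $E$ with bounded vertical derivative, such that the least eigenvalue of $\Phi^2$ is a proper function. Then $(E,\Phi)$ defines a class in $KO_c^0(W)$, and its push-forward $p_![E,\Phi]\in KO^{-n}(N)$ is the index of the family of Clifford-linear operators $\Dir_E+\Phi$ on the fibers. In particular, it vanishes if these operators have a uniform spectral gap at zero.
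\end{theorem}

\begin{theorem}[Connes' measured index theorem, \cite{Con79,MS06}]\label{thm:connes}
Let $\wt M\to M$ be a $\Gamma$-cover of a closed even-dimensional spin manifold. Let $\Omega$ be a compact metrizable $\Gamma$-space with an invariant probability measure. On the foliated space $(\wt M\times\Omega)/\Gamma$ consider a leafwise metric and a Hermitian bundle $E$ with leafwise connection, smooth along the leaves and continuous transversally. If $E$ is topologically the pull-back of a bundle $E_0$ on $M$, then the measured index of the leafwise operator $\Dir_E$ is $\langle\widehat A(M)\ch(E_0),[M]\rangle$. In particular, this number is zero if the operators have a uniform spectral gap at zero on the leaves and their coverings.
\end{theorem}

\subsection{Stretching of metrics}

Let $(X^n,g)$ be a normal Riemannian covering of a closed manifold, with deck group $\Gamma$. We call a smooth tensor on $X$ \emph{bounded} if it is bounded together with each of its covariant derivatives with respect to $g$. A family of tensors is bounded if these bounds are uniform in the parameter.

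\begin{proposition}\label{prop:stretch}
Fix $m\ge8$ and $\eta,\eps>0$. To any bounded functions $F_1,\dots,F_m$ on $X$ with $|dF_i|_g\le1$ one can assign a bounded metric $h\ge g$ and bounded functions $\phi,u_1,\dots,u_m$ such that
\[
|u_i-F_i|\le\eta,\qquad |du_i|_h\le\eps,\qquad
\Sc(h,\phi)\ge\Sc_g-\frac{2000\,n\log m}{\eta^2}.
\]
The assignment commutes with $\Gamma$ and sends bounded families to bounded families. On bounded families it is continuous for the $C^\infty_{\rm loc}$ topology.
\end{proposition}

Note that the loss does not depend on $\eps$. We first describe one step of the construction. Put
\[
\beta=\frac1{\log m}\le\frac12,\qquad \delta=\frac1{m^2}.
\]
Choose a smooth function $L:[0,\infty)\to[1,\infty)$ with
\[
L=\sqrt{1+\delta^2t^2}\ \text{ for }t\le\tfrac14,\qquad
L=\sqrt{1+4t^2}\ \text{ for }t\ge\tfrac12,\qquad
0<\frac{tL'}{L}\le2\ \text{ for }t>0 .
\]
This is possible because the required mean slope of $\log L$ against $\log t$ on $[\frac14,\frac12]$ lies in $(0,\frac12)$. Let $a(t)=\sqrt{1-L(t)^{-2}}$, so that $a'>0$ and $0\le a<1$.

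Given a metric $h$ and functions $\phi$ and $u$, set $t=|du|_h$ and
\begin{equation}\label{eq:step}
U=\frac{a(t)}t\nabla u,\qquad
h'=h+\frac{L(t)^2-1}{t^2}\,du\otimes du,\qquad
\phi'=\phi-\log L(t).
\end{equation}
These objects are smooth, also at the critical points of $u$. They satisfy
\begin{equation}\label{eq:basic}
(h')^{-1}=h^{-1}-U\otimes U,\qquad
e^{\phi'}dV_{h'}=e^\phi dV_h,\qquad
|du|_{h'}=\frac tL\le\frac12 .
\end{equation}

\begin{lemma}\label{lem:identity}
On the set where $du\ne0$, with $\nu=\nabla u/t$,
\[
\Sc(h',\phi')-\Sc(h,\phi)\ \ge\ (\dv_\phi U)^2+2U(\dv_\phi U)+(\nu a)^2 .
\]
\end{lemma}

\begin{proof}
Locally write $h=\lambda^2du^2+h_u$, where $\lambda=1/t$ and $h_u$ is the metric of a level set. Let $A$ be the second fundamental form of the level sets, and mark their operators by $\top$. The Gauss equation and the variation formula for mean curvature give
\[
\Sc_h=\Sc_{h_u}-2\lambda^{-1}\Delta^{\!\top}\lambda-|A|^2-(\tr A)^2-2\nu(\tr A).
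\]
We also have $\Delta\phi=\Delta^{\!\top}\phi+\langle\nabla^{\!\top}\log\lambda,\nabla^{\!\top}\phi\rangle+\nu\nu\phi+(\tr A)\,\nu\phi$. With $H=\dv_\phi\nu=\tr A+\nu\phi$, these formulas combine to
\begin{equation}\label{eq:split}
\Sc(h,\phi)=\Sc(h_u,\phi+\log\lambda)-|\nabla^{\!\top}\log\lambda|^2-|A|^2-\big(H^2+2\nu H\big).
\end{equation}
Passing to $(h',\phi')$ replaces $\lambda,\nu,A$ by $L\lambda,\nu/L,A/L$. It leaves $h_u$, $\phi+\log\lambda$ and $\dv_\phi$ unchanged. So the first term in \eqref{eq:split} is unchanged and the third does not decrease. The second does not decrease either, because
\[
\nabla^{\!\top}\log(L\lambda)=\Big(1-\frac{tL'}L\Big)\nabla^{\!\top}\log\lambda .
\]
To treat the last term, define for a function $c$
\begin{align*}
Q(c)&=\big(\dv_\phi(c\nu)\big)^2+2c\,\nu\big(\dv_\phi(c\nu)\big)\\
&=c^2(H^2+2\nu H)+2H\,\nu(c^2)+\nu\nu(c^2)-(\nu c)^2 .
\end{align*}
The last term in \eqref{eq:split} changes from $-Q(1)$ to $-Q(1/L)$. Since $a^2+L^{-2}=1$,
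\[
Q(1)-Q(1/L)=Q(a)+(\nu a)^2+\big(\nu(1/L)\big)^2 .
\]
As $U=a\nu$, the lemma follows.
\end{proof}

We determine $u$ by the equation
\begin{equation}\label{eq:pde}
\dv_\phi U=\omega(a)\,\psi(u-F),\qquad \sup|u-F|<\eta,
\end{equation}
where
\[
\omega(a)=\big(\delta^2+(1-\delta^2)a^2\big)^{\frac{1-\beta}2},\qquad
\psi(s)=\frac\pi{\beta\eta}\tan\frac{\pi s}{2\eta}.
\]
For $0\le a\le1$ these functions satisfy
\begin{equation}\label{eq:omega}
\begin{gathered}
\max(a,\delta)\le\omega\le\min\big(1,\sqrt\delta+a^{1-\beta}\big),\qquad
0\le a\,\omega'\le(1-\beta)\,\omega,\\
2\psi'=\frac{\pi^2}{\beta\eta^2}+\beta\psi^2 .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:pde}
If $h\ge g$, $\phi$ and $F$ are bounded, then \eqref{eq:pde} has a unique bounded solution $u$. A bounded family of data has a bounded family of solutions, and on such a family $u$ depends continuously on the data in $C^\infty_{\rm loc}$.
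\end{lemma}

\begin{proof}
Since $a'>0$ and $a/t>0$, the equation is elliptic, uniformly so when $|du|$ is bounded. Its linearization has zeroth order coefficient $-\omega\psi'\le-c<0$. The difference of two solutions satisfies a linear equation of the same kind, so uniqueness follows from the maximum principle. The linearization is an isomorphism $C^{2,\alpha}\to C^{\alpha}$ between the uniform H\"older spaces on $X$: solve Dirichlet problems on an exhaustion, with constants as barriers, and apply the interior Schauder estimates.

We use the continuity method with data $sF$, $0\le s\le1$, starting from $u=0$. It suffices to prove a priori estimates, and we write $F$ for $sF$. A solution in the uniform $C^{2,\alpha}$ space is bounded, by Schauder theory. We may therefore assume that the suprema below are attained. Indeed, move a maximizing sequence into a compact set by deck transformations, and pass to a limit of the translated data and solutions. The limiting data obey the same bounds.

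At a maximum of $u-F$ we have $du=dF$ and $\nabla^2u\le\nabla^2F$, so $\dv_\phi U\le C$. Since $\omega\ge\delta$, it follows that $\psi(u-F)\le C/\delta$. The minimum is treated in the same way. Hence $|u-F|\le\eta'<\eta$, where $\eta'$ depends only on the bounds for the data.

Next consider a positive maximum of $t$. There $dt=0$, so $\nabla U=(a/t)\nabla^2u$ is symmetric. Near this point
\[
\nabla_UU=aa'\,(\nu t)\,\nu+\frac{a^2}t\nabla^{\!\top}t ,
\]
which is a positive definite endomorphism applied to $\nabla t$. Thus $\dv_\phi(\nabla_UU)\le0$ at the maximum. The Ricci identity
\[
U(\dv_\phi U)=\dv_\phi(\nabla_UU)-\tr(\nabla U\circ\nabla U)-(\Ric_h-\nabla^2\phi)(U,U)
\]
now gives $U(\dv_\phi U)\le C$, because $|U|_h<1$. On the other hand, differentiating \eqref{eq:pde} at this point gives
\[
U(\dv_\phi U)=\omega\psi'\,\big(at-U(F)\big)\ge\omega\psi'\,a\,\big(t-|dF|_h\big).
\]
Since $\omega\psi'\ge c$, this bounds $t$.

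The equation is now uniformly elliptic. The interior H\"older estimate for the gradient \cite[Theorem 13.1]{GT} and Schauder theory bound all higher derivatives. This proves existence and the uniform bounds. Continuous dependence follows from these bounds, the Arzel\`a--Ascoli theorem and uniqueness.
\end{proof}

The next estimate is the reason for our choice of $L$ and $\omega$. The loss in one step is almost quadratic in the length of $U$, measured in an \emph{earlier} metric.

\begin{lemma}\label{lem:loss}
Let $u$ solve \eqref{eq:pde}. Suppose that $h_0\le h$ is a metric with $|dF|_{h_0}\le1$, and put $y=|U|_{h_0}$. Then
\[
\Sc(h',\phi')\ge\Sc(h,\phi)-\frac{\pi^2}{\beta\eta^2}\Big(4y^{2-\beta}+\frac1m\Big).
\]
\end{lemma}

\begin{proof}
In the interior of $\{du=0\}$ nothing changes, so by continuity we may assume that $du\ne0$. Insert \eqref{eq:pde} into Lemma \ref{lem:identity} and use $U(u)=at$:
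\begin{align*}
\Sc(h',\phi')-\Sc(h,\phi)
&\ge\omega^2\psi^2+2a\omega'\psi\,(\nu a)+(\nu a)^2-2\omega\psi'\big(U(F)-at\big)\\
&\ge\big(\omega^2-(a\omega')^2\big)\psi^2-2\omega\psi'\big(U(F)-at\big)\\
&\ge\beta\omega^2\psi^2-2\omega\psi'\big(U(F)-at\big).
\end{align*}
We have $U(F)\le y\le a\le\omega$. If $y\le at$, the last line is non-negative. Assume that $y>at$. By \eqref{eq:omega} the last line is at least
\[
\beta\psi^2\omega\,(\omega-y)-\frac{\pi^2}{\beta\eta^2}\,\omega y\ \ge\ -\frac{\pi^2}{\beta\eta^2}\,\omega y .
\]
If $t\le\frac14$, then $\omega y\le a\le\delta$. If $t>\frac14$, then $a<4y$, and so $\omega y\le\sqrt\delta+4y^{2-\beta}$. Since $\sqrt\delta=1/m$, both cases give the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stretch}]
We first halve all the gradients. Suppose that $(h_0,\phi_0)$ is bounded, $h_0\ge g$, and $|dF_i|_{h_0}\le1$ for all $i$. For $i=1,\dots,m$ in turn, let $u_i$ solve \eqref{eq:pde} with data $(h_{i-1},\phi_{i-1},F_i)$, and define $U_i$, $h_i$, $\phi_i$ by \eqref{eq:step}. The metrics increase, so $|du_i|_{h_m}\le\frac12$ for every $i$. By \eqref{eq:basic},
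\[
\sum_{i=1}^mU_i\otimes U_i=h_0^{-1}-h_m^{-1}\le h_0^{-1}.
\]
Taking the trace with respect to $h_0$, we see that the functions $y_i=|U_i|_{h_0}$ satisfy $\sum y_i^2\le n$. By H\"older's inequality and the choice of $\beta$,
\[
\sum_{i=1}^my_i^{2-\beta}\le m^{\beta/2}n^{1-\beta/2}\le\sqrt e\,n .
\]
Summing the estimates of Lemma \ref{lem:loss} gives
\begin{equation}\label{eq:round}
\Sc(h_m,\phi_m)\ge\Sc(h_0,\phi_0)-\frac{80\,n\log m}{\eta^2}.
\end{equation}
We call this procedure a round.

Start from $(g,0)$ and $u_i^0=F_i$, and put $\eta_j=\frac\eta3(\frac23)^j$. Before round $j=0,1,2,\dots$ the functions $u_i^j$ have gradient at most $2^{-j}$ in the current metric. Apply a round to the functions $2^ju_i^j$, with $2^j\eta_j$ in place of $\eta$, and divide the resulting functions by $2^j$ to obtain $u_i^{j+1}$. Stop when $2^{-j}\le\eps$. Each function has moved by at most $\sum\eta_j=\eta$. By \eqref{eq:round} the total loss is at most
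\[
\frac{720\,n\log m}{\eta^2}\sum_{j\ge0}\Big(\frac9{16}\Big)^j<\frac{2000\,n\log m}{\eta^2}.
\]
The number of steps depends only on $m$ and $\eps$. The remaining assertions therefore follow from Lemma \ref{lem:pde}, with equivariance a consequence of uniqueness.
\end{proof}

\subsection{Equivariant families of stretched metrics}\label{sec:families}

Let $(M^n,g)$ be closed and connected with $\Sc_g\ge1$. Let $\wt M\to M$ be a connected normal cover with deck group $\Gamma$. Fix $o\in\wt M$ and a radius $\rho>\max(4,\diam M)$. Call two distinct elements $\gamma,\gamma'\in\Gamma$ \emph{adjacent} if $\dist_g(\gamma o,\gamma'o)\le4\rho$, and let
\[
k=\max\big(3,\ \#\{\gamma\in\Gamma:\dist_g(o,\gamma o)\le4\rho\}\big).
\]
The orbit grows at most exponentially, so $\log k=O(\rho)$. We can therefore fix $\rho$, once and for all, such that
\begin{equation}\label{eq:rho}
\frac{2000\,n\log(k^2)}{(\rho/4)^2}\le\frac12 .
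\end{equation}

\emph{The target.} Let $\wt K$ be the Rips complex whose simplices are the sets of pairwise adjacent elements of $\Gamma$. It is connected and locally finite, and each simplex has at most $k$ vertices. The action of $\Gamma$ has finite stabilizers, and $K=\wt K/\Gamma$ is a compact polyhedron.

We call a map $G:\wt M\to\wt K$ \emph{local} if its barycentric coordinates $G_\gamma$ are smooth and $G_\gamma$ vanishes outside $B_g(\gamma o,2\rho)$. We write $|dG|=\sum_\gamma|dG_\gamma|$. Convex combinations of local maps are well defined and local.

A map defined on $\wt K$ or $K$ is called \emph{smooth} if it is locally a smooth function of the barycentric coordinates. Smooth functions separate the points of $K$. By the Stone--Weierstrass theorem, every continuous map from $K$ to a closed manifold is thus homotopic to a smooth map $\iota$. By compactness of $K$,
\begin{equation}\label{eq:iota}
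|d(\iota\circ G)|\le C_\iota|dG|
\end{equation}
for every local map $G$ and every metric on $\wt M$.

Choose a smooth function $F_e:\wt M\to[0,\rho]$ with $|dF_e|_g\le1$, equal to $\rho$ on the closed ball of radius $\diam M$ about $o$, and compactly supported in $B_g(o,2\rho)$. Put $F_\gamma=F_e\circ\gamma^{-1}$. The functions $F_\gamma/\sum_{\gamma'}F_{\gamma'}$ are the coordinates of an equivariant local map $G^0$.

\emph{The parameters.} Let $\Omega$ be the compact $\Gamma$-space of all colorings $c:\Gamma\to\{1,\dots,k\}$ in which adjacent elements have different colors. It is non-empty, since each element has fewer than $k$ neighbors. Let $Z$ be the join of $k$ copies of $\Omega$. We write its points as
\[
z=(s_j,c_j)_{j=1}^k,\qquad s_j\in[0,1],\qquad\max_js_j=1,\qquad c_j\in\Omega,
\]
where $c_j$ is ignored if $s_j=0$. This is a compact metrizable $\Gamma$-space.

\begin{lemma}\label{lem:family}
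For every $\eps>0$ there is a bounded family $(h_z,\phi_z,G_z)_{z\in Z}$ of metrics $h_z\ge g$, functions $\phi_z$ and local maps $G_z$ on $\wt M$, such that
\[
\Sc(h_z,\phi_z)\ge\tfrac12,\qquad|dG_z|_{h_z}\le\eps .
\]
The family is $\Gamma$-equivariant, and it is continuous in $z$ for the $C^\infty_{\rm loc}$ topology.
\end{lemma}

\begin{proof}
For $z\in Z$ consider the $m=k^2$ functions
\[
F_{j,i}=s_j\sum_{c_j(\gamma)=i}F_\gamma,\qquad1\le i,j\le k,
\]
in lexicographic order. In each sum the balls $B_g(\gamma o,2\rho)$ are disjoint. So these functions are $1$-Lipschitz and form a bounded, continuous, equivariant family. Apply Proposition \ref{prop:stretch} with $\eta=\rho/4$ and with $\eps/(2m)$ in place of $\eps$. We obtain $h_z$, $\phi_z$ and functions $u_{j,i}$, and \eqref{eq:rho} gives the curvature bound.

Let $\chi:\R\to[0,1]$ be smooth, with $|\chi'|\le1$, equal to $0$ on $(-\infty,\rho/3]$ and to $1$ on $[2\rho/3,\infty)$. On the support of $\chi(u_{j,i})$ we have $F_{j,i}\ge\rho/12$. Hence there is a unique decomposition
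\[
\chi(u_{j,i})=\sum_{c_j(\gamma)=i}b_{j,\gamma}
\]
into smooth functions $b_{j,\gamma}\ge0$ supported in $B_g(\gamma o,2\rho)$. They vanish if $s_j<\frac1{12}$, and they depend continuously on $z$. Put $b_\gamma=\sum_jb_{j,\gamma}$.

Some $s_j$ equals $1$, and at each point of $\wt M$ some $F_\gamma$ equals $\rho$. Therefore $\sum_\gamma b_\gamma\ge1$. Also $\sum_\gamma|db_\gamma|_{h_z}\le\sum_{j,i}|du_{j,i}|_{h_z}\le\eps/2$. The map $G_z$ with coordinates $b_\gamma/\sum_{\gamma'}b_{\gamma'}$ has the required properties.
\end{proof}

For the rest of this subsection assume that $\Gamma$ is torsion-free, so that it acts freely on $\wt K$. Embed $K$ in $\R^q$, where $q>n$ is divisible by $8$, and let $N$ be the double of a smooth compact regular neighborhood of $K$. Then $N$ is a closed, connected, stably parallelizable $q$-manifold that retracts onto $K$. Pulling back $\wt K\to K$ by the retraction gives a $\Gamma$-cover $\wt N\to N$.

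Let $\iota:K\to N$ be a smooth map homotopic to the inclusion, and denote its equivariant lift $\wt K\to\wt N$ by the same letter. The map $\iota G^0:\wt M\to\wt N$ descends to a map $f_N:M\to N$. Define
\[
W=(\wt M\times\wt N)/\Gamma,\qquad Y=(\wt N\times\wt N)/\Gamma,\qquad
\Psi_0:W\to Y,\quad\Psi_0[x,z]=[\iota G^0(x),z].
\]
The manifold $W$ is connected and has dimension $n+q$. It has projections $r:W\to M$ and $p:W\to N$, and the fibers of $p$ are copies of $\wt M$. Fix a metric $g_N$ on $N$, and give $Y$ the metric lifted from $N\times N$. Let
\[
\Theta=\{[z,z]:z\in\wt N\}\subset Y
\]
be the diagonal. It is a copy of $N$ with normal bundle $TN$. The map $\Psi_0$ is proper and transverse to $\Theta$, and
\begin{equation}\label{eq:graph}
\Psi_0^{-1}(\Theta)=\{[x,\iota G^0(x)]:x\in\wt M\}\cong M .
\end{equation}
On this copy of $M$, the map $r$ is the identity and $p$ equals $f_N$. None of these objects depends on $\eps$.

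\begin{lemma}\label{lem:total}
For every $\eps>0$ there are a complete metric $\hat h$ on $W$, a function $\phi$, and a smooth map $\Psi:W\to Y$ properly homotopic to $\Psi_0$, such that
\[
\Sc(\hat h,\phi)\ge\tfrac14,\qquad|d\Psi|_{\hat h}\le\eps .
\]
The restriction of $(\hat h,\phi)$ to each fiber of $p$ satisfies the same curvature bound.
\end{lemma}

\begin{proof}
We first map $\wt N$ to the parameter space. The barycenters $v$ of the simplices of $\wt K$ form a free $\Gamma$-set, so we can choose colorings $c(v)\in\Omega$ equivariantly. A point of the barycentric subdivision has the form $\sum_{j=1}^k\lambda_jv_j$, where $v_j$ is the barycenter of a simplex with $j$ vertices whenever $\lambda_j>0$. Send this point to $(\lambda_j/\max_i\lambda_i,\,c(v_j))_j\in Z$. Composing with the retraction gives an equivariant continuous map $\zeta:\wt N\to Z$. Use $\zeta$ to pull back the family of Lemma \ref{lem:family}, taken with a small number $\eps'$ in place of $\eps$.

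The pulled back family is continuous for \emph{uniform} convergence on $\wt M$, with derivatives of any fixed order. To see this, let $z_l\to z$ in $\wt N$. Then $s_j(z_l)\to s_j(z)$, and $c_j(z_l)=c_j(z)$ for large $l$ whenever $s_j(z)>0$. So for any $\gamma_l\in\Gamma$ the distance between $\gamma_l\zeta(z_l)$ and $\gamma_l\zeta(z)$ in $Z$ tends to zero. The claim follows from equivariance and the compactness of $Z$ and $M$.

Next we smooth the dependence on $z$. Take a partition of unity on $N$ with small supports, and lift it to a $\Gamma$-invariant partition of unity $(\theta_\alpha)$ on $\wt N$. Choose points $z_\alpha$ in the supports equivariantly, and replace the family by
\[
\sum_\alpha\theta_\alpha(z)\,(h_{z_\alpha},\phi_{z_\alpha},G_{z_\alpha}).
\]
The new family is equivariant and smooth in $(x,z)$, with bounded derivatives. If the supports are small enough, it satisfies $\Sc(h_z,\phi_z)\ge\frac13$ and $|dG_z|_{h_z}\le2\eps'$.

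For $T\ge1$ define
\[
\hat h=h_z+T^2g_N,\qquad\phi[x,z]=\phi_z(x),\qquad\Psi[x,z]=[\iota G_z(x),z].
\]
The metric is complete, because $\hat h\ge g+g_N$. Since the derivatives in $z$ are bounded, we have, uniformly on $W$,
\[
\Sc(\hat h,\phi)=\Sc(h_z,\phi_z)+O(T^{-2}),\qquad|d\Psi|_{\hat h}\le2C_\iota\eps'+O(T^{-1}).
\]
Choose $\eps'$ small and then $T$ large. Finally, the linear homotopy from $G^0$ to $G_z$ consists of local maps. It therefore gives a homotopy from $\Psi_0$ to $\Psi$ that stays within bounded distance of $\Psi_0$, and such a homotopy is proper.
\end{proof}

\section{Proofs of Main Theorems}\label{sec:proofs}

In Theorems \ref{thm:skeleton} and \ref{thm:spin} we may replace $\Gamma$ by the image of $\pi_1(M)$, and scale the metric so that $\Sc_g\ge1$. We then use the notation of Section \ref{sec:families} for the $\Gamma$-cover $\wt M$ classified by $f$. When $\Gamma$ is torsion-free, $f$ is homotopic to the composition of $f_N$ with the map $N\to B\Gamma$ that classifies $\wt N$.

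\begin{proof}[Proof of Theorem \ref{thm:skeleton}]
Fix a smooth triangulation of $\Theta\cong N$, and let $S$ be the $(q-n+1)$-skeleton of the dual cell decomposition. Then $\Theta\setminus S$ deformation retracts onto the $(n-2)$-skeleton of $\Theta$. The set $S$ is compact, and it is a finite union of submanifolds whose codimension in $Y$ is at least $n+q-1$.

\medskip
\textbf{Step 1.} \emph{The map $\Psi_0$ is properly homotopic to a map $\Psi_1$ that misses $S$.}

Embed $Y$ properly in a Euclidean space, and let $\mathrm{pr}$ be the projection of a tubular neighborhood onto $Y$. Choose compact neighborhoods $Y_0\subset Y_1$ of $\Theta$ and a cut-off function $\theta:Y\to[0,1]$ that equals $1$ on $Y_0$ and is supported in the interior of $Y_1$. After making these choices, take $\hat h$, $\phi$ and $\Psi$ from Lemma \ref{lem:total}, with $\eps$ small.

By \eqref{eq:form} and Theorem \ref{thm:width}, the manifold $(W,\hat h)$ maps to a complex of dimension at most $n+q-2$, with fibers of diameter at most $2w_{n+q}$. Hence the compact set $W_1=\Psi^{-1}(Y_1)$ has a finite cover by non-empty relatively open sets $O_\alpha$, of multiplicity at most $n+q-1$, whose members have diameter at most $2w_{n+q}+1$. Let $(\xi_\alpha)$ be a subordinate partition of unity. Choose points $y_\alpha$ in the Euclidean space within distance $\eps$ of $\Psi(O_\alpha)$, and set
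\[
\Psi'=\sum_\alpha\xi_\alpha\,y_\alpha\quad\text{on }W_1 .
\]
Then $|\Psi'-\Psi|\le C\eps$, with $C$ independent of $\eps$. The image of $\Psi'$ lies in finitely many affine simplices of dimension at most $n+q-2$. The set $\mathrm{pr}^{-1}(S)$ has codimension at least $n+q-1$. By Sard's theorem these simplices miss it for a generic choice of the $y_\alpha$.

Define
\[
\Psi_1=\mathrm{pr}\big(\theta(\Psi)\,\Psi'+(1-\theta(\Psi))\,\Psi\big).
\]
For small $\eps$ this map is well defined, and it is homotopic to $\Psi$ by a compactly supported homotopy. Since it is within $O(\eps)$ of $\Psi$, we have $\Psi_1^{-1}(\Theta)\subset\Psi^{-1}(Y_0)$. On the latter set $\Psi_1=\mathrm{pr}\circ\Psi'$, so $\Psi_1$ misses $S$.

\medskip
\textbf{Step 2.} \emph{There are a compact $(n+1)$-manifold $V$ with $\partial V=M\sqcup M'$ and a retraction $r:V\to M$, such that $TV$ is stably isomorphic to $r^*TM$ and $f\circ r|_{M'}$ is homotopic to a map into the $(n-2)$-skeleton of $B\Gamma$.}

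Missing the compact set $S$ is preserved by small perturbations of a proper map. So we may assume that $\Psi_1$ and the proper homotopy $W\times[0,1]\to Y$ from $\Psi_0$ to $\Psi_1$ are smooth and transverse to $\Theta$. Let $V$ be the preimage of $\Theta$ under this homotopy. By \eqref{eq:graph}, it is a compact bordism from $M$ to $M'=\Psi_1^{-1}(\Theta)$. The projection $r:W\to M$ gives a retraction of $V$ onto $M$.

We have $TW=r^*TM\oplus p^*TN$, and the normal bundle of $V$ is a pull-back of $TN$. Since $TN$ is stably trivial, $TV$ is stably isomorphic to $r^*TM$.

The $\Gamma$-cover $\wt M\times\wt N\to W$ is classified by $f\circ r$. It is also the pull-back of $\wt N\times\wt N\to Y$ under $\Psi_0$, and hence under $\Psi_1$. Thus $f\circ r|_{M'}$ factors up to homotopy through $\Psi_1:M'\to\Theta\setminus S$, and so through an $(n-2)$-dimensional complex. Cellular approximation completes this step.

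\medskip
\textbf{Step 3.} \emph{Passage from $M'$ to $M$.}

We use surgery and obstruction theory, in the spirit of \cite{BD10}. The basic observation is the following. Let $V$ be a connected compact bordism between closed $n$-manifolds $M_0$ and $M'$, let $2\le d\le n$, and suppose that
\begin{equation}\label{eq:conn}
H_j(V,M_0;A)=0\quad\text{for all }j\le n-d\text{ and all local systems }A .
\end{equation}
If a map $V\to B\Gamma$ can be deformed into the $d$-skeleton on $M'$, then it can be so deformed on all of $V$. Indeed, the obstructions lie in the groups
\[
H^j\big(V,M';\pi_j(B\Gamma,B\Gamma^{(d)})\big),\qquad j\ge d+1,
\]
with local coefficients. These groups vanish by \eqref{eq:conn} and Poincar\'e--Lefschetz duality.

By Step 2, $r:V\to M$ is a normal map. Surgery below the middle dimension \cite[Theorem 1.2]{Wall}, performed in the interior of $V$, makes $r$ an $i$-connected map whenever $2i\le n+1$. It preserves the boundary, the restriction of $r$ to the boundary, and the stable isomorphism $TV\cong r^*TM$.

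Suppose that $n\ge5$. We can then make $r$ a $3$-connected map. Since $r$ is a retraction, the inclusion $M\subset V$ induces isomorphisms on $\pi_j$ for $j\le2$. So the pair $(V,M)$ is $2$-connected, and \eqref{eq:conn} holds with $d=n-2$. Hence $f\circ r$ deforms into the $(n-2)$-skeleton, and so does its restriction $f$. This proves (1).

Suppose that $n=4$. We can make $r$ a $2$-connected map. Then $(V,M)$ is $1$-connected, and \eqref{eq:conn} with $d=3$ gives the first assertion of (2). For the second we use the standard construction from the stable classification of $4$-manifolds \cite{Kre99}. The kernel of $r_*:\pi_2(V)\to\pi_2(M)$ is isomorphic to $\pi_2(V,M)$, and so is finitely generated over $\Z[\pi_1M]$. Represent generators by $l$ disjoint embedded $2$-spheres in the interior of the $5$-manifold $V$. Their normal bundles are stably trivial of rank three, hence trivial.

Let $M^+$ be a regular neighborhood of the union of $M$, these spheres, and arcs joining them to $M$. Then $(V,M^+)$ is $2$-connected. The closure $V_0$ of $V\setminus M^+$ is a bordism from $M_0=M\,\#\,l(\mathbb S^2\times\mathbb S^2)$ to $M'$, and $\pi_1(V_0)=\pi_1(V)$ by general position. By excision, $(V_0,M_0)$ satisfies \eqref{eq:conn} with $d=2$. Thus $f\circ r|_{M_0}$ deforms into the $2$-skeleton. This map induces the same homomorphism of fundamental groups as the composition in the statement, so the two maps are homotopic.
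\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:inessential}]
In all cases $f$ deforms into the $(n-1)$-skeleton, so $f_*[M]=0$. For $n\ge5$, the assertion on cohomology is immediate from Theorem \ref{thm:skeleton}(1). For $n=4$ it follows from Theorem \ref{thm:skeleton}(2), because the collapse map has degree one and is therefore injective on cohomology with local coefficients.
\end{proof}

We turn to the spin case.

\begin{proof}[Proof of Theorem \ref{thm:spin}]
We begin with (1). A stable framing makes $N$ a spin manifold. The normal bundle of $\Theta\subset Y$ is then spin, of rank $q\equiv0$ mod $8$, so it has a Thom class $\tau\in KO_c^0(Y)$. Let $i:M\to W$ be the embedding \eqref{eq:graph}. By transversality, $\Psi_0^*\tau=i_!(1)$ up to sign. Since $p\circ i=f_N$,
\begin{equation}\label{eq:dual}
p_!\Psi_0^*\tau=\pm(f_N)_!(1)\in KO^{q-n}(N)=KO^{-n}(N).
\end{equation}
The class $(f_N)_!(1)$ is Poincar\'e dual to $(f_N)_*[M]_{KO}$. As $f$ factors through $f_N$, it is enough to show that \eqref{eq:dual} vanishes.

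Represent $\tau$ by a graded Euclidean bundle $E=E^0\oplus E^1$ on $Y$, where $E^0$ and $E^1$ are identified with one trivial bundle outside a compact set. Choose a metric connection that is trivial there, after enlarging the compact set. Outside this set, let $\sigma$ be the odd involution that exchanges $E^0$ and $E^1$. Put $\Phi=v\sigma$, where $v\ge0$ is a smooth proper function on $Y$ that has bounded gradient and vanishes near the compact set. Then $[E,\Phi]=\tau$, and both $R^E$ and $\nabla\Phi$ are bounded.

Now take $\hat h$, $\phi$ and $\Psi$ from Lemma \ref{lem:total}. The bundle $\Psi^*E$ has curvature $O(\eps^2)$, and $\Psi^*\Phi$ has derivative $O(\eps)$. The anticommutator of the Dirac operator with $\Psi^*\Phi$ is bounded by a constant times this derivative. On each fiber of $p$, inequality \eqref{eq:gap} therefore gives
\[
\big\|(\Dir_{\Psi^*E}+\Psi^*\Phi)s\big\|^2\ \ge\ \|\Dir_{\Psi^*E}\,s\|^2-C\eps\|s\|^2\ \ge\ \Big(\frac1{16}-C\eps^2-C\eps\Big)\|s\|^2,
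\]
with $C$ independent of $\eps$ and of the fiber. For small $\eps$, Theorem \ref{thm:family} shows that $p_!\Psi^*\tau=0$. Since $\Psi$ is properly homotopic to $\Psi_0$, the class \eqref{eq:dual} is zero. This proves (1).

\medskip
Finally we prove (2). We may assume that $n$ is even. Otherwise, replace $M$ by $M\times\mathbb S^1$ and $\Gamma$ by $\Gamma\times\Z$, and multiply $x$ by the generator of $H^1(\mathbb S^1)$. We may then also assume that $x$ has even degree.

The stabilizers of the action on $\wt K$ are finite, so the projection $(E\Gamma\times\wt K)/\Gamma\to K$ is an isomorphism in rational cohomology. It follows that $f^*x$ is the pull-back of a class on $K$ under the map $M\to K$ induced by $G^0$. The even rational cohomology of the compact polyhedron $K$ is spanned by Chern characters. Hence it suffices to prove that
\begin{equation}\label{eq:ahat}
\big\langle\widehat A(M)\,\ch\big((\kappa G^0)^*E\big),[M]\big\rangle=0
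\end{equation}
whenever $\kappa$ is a smooth map from $K$ to a complex Grassmannian and $E$ is the tautological bundle.

The space $\Omega$ has an invariant probability measure. Indeed, give the elements of $\Gamma$ independent labels, uniformly distributed in $[0,1]$. Give each element the least color that is not used by an adjacent element with a smaller label. The adjacency graph has bounded degree, so almost surely it contains no infinite path with decreasing labels, and the rule defines a coloring. The law of this coloring is invariant.

Regard $\Omega$ as the first factor of the join $Z$, and restrict to it the family of Lemma \ref{lem:family}. On $(\wt M\times\Omega)/\Gamma$ we obtain a leafwise metric and weight with $\Sc(h,\phi)\ge\frac12$, together with the map $[x,c]\mapsto\kappa G_c(x)$ to the Grassmannian. By \eqref{eq:iota}, the pull-back of $E$ under this map has leafwise curvature $O(\eps^2)$. By the linear homotopy from $G_c$ to $G^0$, this bundle is topologically the pull-back of the bundle $(\kappa G^0)^*E$ on $M$. For small $\eps$, inequality \eqref{eq:gap} gives a uniform spectral gap on all leaves and their coverings. Theorem \ref{thm:connes} now yields \eqref{eq:ahat}.
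\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stable}]
The class of $M\times J^l$ in $KO_{n+8l}(B\Gamma)$ corresponds to $f_*[M]_{KO}$ under Bott periodicity. If $M\times J^l$ has positive scalar curvature, this class vanishes by Theorem \ref{thm:spin}(1). Conversely, Rosenberg and Stolz \cite{RS95} proved, for any fundamental group, that the vanishing of $f_*[M]_{KO}$ in $KO_n(B\Gamma)$ implies that $M\times J^l$ admits positive scalar curvature for some $l$.
\end{proof}

\end{document}
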